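\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,bm,enumerate,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\af}{\mathfrak a}
\newcommand{\uu}{\bm u}
\newcommand{\vv}{\bm v}
\newcommand{\hh}{\bm h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Gaussian upper bounds and the Kato square root property]{Gaussian upper bounds imply the Kato square root property for systems of elliptic operators}
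\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an upper bound for the heat kernel is enough to solve the Kato square root problem. Let $S$ be an operator of gradient type on a doubling space, and assume that $e^{-tS^*S}$ has a Gaussian upper bound, or that $S$ satisfies the corresponding Nash inequality. Then the domain of $\sqrt{S^*AS}$ is the domain of $S$, for every bounded, measurable, uniformly accretive matrix-valued function $A$. No Poincar\'e inequality, lower kernel bound or extension operator is needed. The result applies to strongly coupled systems with unbounded potentials, under Neumann or mixed conditions on any open set where the Sobolev embedding holds, and to covariant derivatives on manifolds without assumptions on the curvature.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the square roots of operators of the form
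\begin{equation}\label{op}
L=S^*AS.
\end{equation}
Here $S$ is a closed first-order operator acting on $\C^m$-valued functions, whose domain $\V$ carries the boundary conditions, and $A$ is a bounded, measurable, complex matrix-valued function with uniformly positive real part. Our starting point is the system
\begin{equation}\label{sys}
\mathcal Au=-\sum_{h,k=1}^dD_h\big((q_{hk}I+A^{hk})D_ku\big)+\sum_{h=1}^d\big(B^hD_hu-D_h(C^hu)\big)+(V+W)u,
\end{equation}
with possibly unbounded coefficients, studied by Angiuli, Lorenzi and Mangino \cite{ALM} on open subsets of $\R^d$. After a shift it takes the form \eqref{op} with $Su=(Q^{1/2}\nabla u,V_S^{1/2}u)$, where $Q=(q_{hk})$ and $V_S$ is the symmetric part of $V$. When the matrices $A^{hk}$ vanish, Gaussian-type kernel estimates are obtained in \cite{ALM} from the invariance of $\V$ under truncation and from a Sobolev inequality. The domains of the operators are described there only abstractly.

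Our aim is to show that, in a doubling geometry, these two ingredients also determine the domain of $\sqrt L$, however strong the coupling. Let $S$ be of gradient type (Hypotheses \ref{hyp}(ii)--(iii)) on a connected, unbounded, doubling metric measure space. Assume that the kernel of the self-adjoint semigroup $e^{-tS^*S}$ satisfies
\begin{equation}\label{UE}
|k(t,x,y)|\le C_0\big[\mu(B(x,\sqrt t))\,\mu(B(y,\sqrt t))\big]^{-1/2},
\end{equation}
which is a consequence of the usual Gaussian upper bound. We prove that, for every $A$ as above,
\begin{equation}\label{kato-intro}
D(\sqrt L)=\V,\qquad \|\sqrt Lu\|\simeq\|Su\|.
\end{equation}
If the assumptions hold only at small scales, the same is true with $\|u\|$ added to both sides (Theorem \ref{main} and Corollary \ref{cor}). Nothing is required of the kernel of $e^{-tL}$.

The question whether \eqref{kato-intro} holds goes back to Kato \cite{Kato} and Lions \cite{Lions}, and the answer is negative for abstract forms \cite{McI72}. On $\R^d$ it was settled in \cite{CMM} for $d=1$, in \cite{AHLMT} for every $d$, and in \cite{AHMT} for systems. Boundary conditions were treated on Lipschitz domains in \cite{AT,AKM}, and on domains which are locally uniform near the Neumann part in \cite{BEH}; see \cite{BR} for Robin conditions. Further results concern manifolds with bounds on the curvature \cite{Mor,BM}, Muckenhoupt weights \cite{CR,BrR} and potentials in reverse H\"older classes \cite{MT}. These proofs use a Poincar\'e inequality, on the space itself or after extension, together with the Euclidean structure or some extra regularity of $S^*S$. On a doubling manifold the Poincar\'e inequality amounts to two-sided Gaussian bounds \cite{SC}. The upper bound alone is the assumption under which Coulhon and Duong \cite{CD} treated the Riesz transform, and it is considerably weaker. It holds, for instance, on the connected sum of two copies of $\R^d$, and for the Neumann problem on a cube with an arbitrary plane crack.

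Two difficulties arise in this generality. First, a function with a very small gradient need not be close to a constant, and there are no affine functions on which a $T(b)$ argument could be built. Second, the gradient of a harmonic function need not satisfy any reverse H\"older inequality, since almost all its energy may sit near a few thin necks.

The key tool is Theorem \ref{key}. Among sufficiently many harmonic functions there is a combination whose gradient is much smaller in $L^2$-mean on a ball than in $L^1$-mean on a larger ball. Its proof combines the truncation estimate of Boccardo and Gallou\"et \cite{BG}, the isotropic normalization of Tyler \cite{Ty} and Forster \cite{Fo}, De Giorgi's iteration, and the determinant argument of Colding and Minicozzi \cite{CM} and Li \cite{Li}. Through a Bellman function and the minimax theorem, it yields a substitute for Dorronsoro's theorem \cite{Do}, in which affine functions are replaced by spaces of bounded dimension. (For approximation by harmonic functions in spaces with a Poincar\'e inequality, see \cite{Hy}.) We then embed $A^*$ in a family of matrices $A_z$ which are Hermitian for real $z$. In that case the required square function estimate is a telescoping sum, and the bound on the dimension lets us reach $A^*$ by polynomial interpolation. This last idea is adapted from the proof of the matrix Carleson embedding theorem by Culiuc and Treil \cite{CT}, who credit it to Nazarov.

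Section \ref{s2} contains the assumptions and their first consequences, and Section \ref{s3} the result on harmonic functions. The finite-dimensional approximation is constructed in Section \ref{s4} and the main theorem is proved in Section \ref{s5}. Section \ref{s6} is devoted to examples, including \eqref{sys}. A covering lemma is deferred to the appendix.

\medskip
\noindent{\bf Notation.} Throughout, $(X,\rho)$ is a metric space and $\mu$ is a Borel measure, finite and positive on balls. Balls are open, $r_B$ is the radius of $B$, and $\lambda B$ is the concentric ball of radius $\lambda r_B$. We write $\langle\cdot,\cdot\rangle_E$ and $\|\cdot\|_E$ for the inner product (linear in the first entry) and the norm of $L^2(E)$, and we omit $E$ when $E=X$. The $L^1(X)$-norm is $\|\cdot\|_1$, and $\fint$ denotes a mean value. The Euclidean inner product and norm are $(\cdot,\cdot)$ and $|\cdot|$.

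Bold letters denote tuples $\uu=(u_1,\dots,u_n)$ of $\C^m$-valued functions, with $|\uu|^2=\sum_i|u_i|^2$. The operator $S$ acts on each entry. For $T\in\C^{n\times n}$ and $c\in\C^n$ we set $(T\uu)_i=\sum_jT_{ij}u_j$ and $c^*\uu=\sum_i\overline{c_i}u_i$. For $s>0$, we let $\tau_s\uu=\min\{1,s/|\uu|\}\,\uu$. For a Hermitian form $p$ we write $p(u)=p(u,u)$.

\section{Preliminaries}\label{s2}

We first recall the quadratic estimate which turns \eqref{kato-intro} into a statement on resolvents (see \cite{McI86} and \cite[Chapter 7]{Ha}).

\begin{thm}[McIntosh]\label{mci}
If $L$ is an m-accretive operator in a Hilbert space, then, with absolute constants,
\[
\|\sqrt Lu\|^2\simeq\int_0^\infty\|tL(1+t^2L)^{-1}u\|^2\,\frac{dt}t,\qquad u\in D(L).
\]
\end{thm}

Let $\Omega\subseteq X$ be a Borel set; functions on $\Omega$ are extended by zero. Let $S$ be a closed operator from $L^2(\Omega;\C^m)$ to $L^2(X;\C^M)$ with dense domain $\V$. For an open set $U\subseteq X$ we define
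\[
\V(U)=\{u\in\V:\ u=0\text{ and }Su=0\text{ a.e. outside }U\}.
\]

\begin{hyp}\label{hyp}
There exist $r_0\in\,]0,\infty]$, $C_0\ge2$, $\nu>0$ and $\kappa\in\,]0,1]$ such that:
\begin{enumerate}[\rm (i)]
\item $\mu(2B)\le C_0\mu(B)$ for every ball with $r_B\le r_0$;
\item if $u\in\V$ and $\eta:X\to\R$ is bounded and Lipschitz, then $\eta u\in\V$ and
\[
|S(\eta u)-\eta Su|\le C_0\Lip(\eta)|u|\chi_{\supp\eta}\quad\text{a.e.};
\]
\item if $n\ge1$, $\uu\in\V^n$ and $s>0$, then $\tau_s\uu\in\V^n$ and
\[
|S\tau_s\uu|^2\le\re(S\uu,S\tau_s\uu)\quad\text{a.e.};
\]
\item if $r_B\le r_0$, $u\in\V(B)$ and $s>0$, then
\begin{equation}\label{nash}
\|u\|^2\le s\,r_B^2\|Su\|^2+C_0s^{-\nu/2}\mu(B)^{-1}\|u\|_1^2;
\end{equation}
\item $A:X\to\C^{M\times M}$ is measurable, with $\re(A\xi,\xi)\ge\kappa|\xi|^2$ and $|A\xi|\le\kappa^{-1}|\xi|$ a.e., for every $\xi\in\C^M$.
\end{enumerate}
\end{hyp}

We denote by $L$ the m-accretive operator in $L^2(\Omega;\C^m)$ associated with the closed sectorial form $\af(u,v)=\langle ASu,Sv\rangle$ on $\V$. Until the end of Section \ref{s5}, Hypotheses \ref{hyp} are in force unless otherwise stated, and $C$ denotes constants which depend only on $C_0,\nu,\kappa,m$.

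\begin{rmk}\label{rem}
(i) Conditions (ii) and (iii) are the Leibniz rule and a pointwise Beurling--Deny condition. By (ii), $\eta u\in\V(U)$ whenever $\supp\eta\subseteq U$. Hence $\V(U)$ is dense in $L^2(U\cap\Omega;\C^m)$.

(ii) By optimization in $s$ and Young's inequality, \eqref{nash} is equivalent, up to constants, to the Nash inequality
\begin{equation}\label{nash2}
\|u\|^{2+4/\nu}\le Cr_B^2\mu(B)^{-2/\nu}\|Su\|^2\|u\|_1^{4/\nu}.
\end{equation}

(iii) The assumptions are preserved if $\mu$ is multiplied by a constant, or if $(\rho,S,r_0)$ is replaced by $(\rho/r,rS,r_0/r)$. So any given ball can be normalized to $r_B=\mu(B)=1$.
\end{rmk}

The link between \eqref{nash} and the heat kernel is classical \cite{Gr}. We include the implication that we need.

\begin{prop}\label{kernel}
Assume only Hypothesis $\ref{hyp}(i)$, that $X$ is connected with $r_0\le\diam X$, and that $e^{-tS^*S}$ has a kernel satisfying \eqref{UE} for $0<t\le r_0^2$. Then Hypothesis $\ref{hyp}(iv)$ holds, after dividing $r_0$ and multiplying $C_0$ by constants which depend only on $C_0$.
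\end{prop}

\begin{proof}
Let $u\in\V(B)$ and $r=r_B$. By the spectral theorem and \eqref{UE}, for $sr^2\le r_0^2$,
\begin{equation}\label{spec}
\|u\|^2\le sr^2\|Su\|^2+\langle e^{-sr^2S^*S}u,u\rangle\le sr^2\|Su\|^2+\frac{C_0\|u\|_1^2}{\inf_{x\in B}\mu(B(x,\sqrt s\,r))}.
\end{equation}
If $R<r_0/4$, then by connectedness $B(x,3R)\setminus B(x,R)$ contains a ball of radius $R$, so that $\mu(B(x,3R))\ge(1+C_0^{-2})\mu(B(x,R))$. Hence there is $s_0=s_0(C_0)$ such that, if $r/r_0$ is small enough, the infimum in \eqref{spec} is at least $2C_0\mu(B)$ for $s=s_0$. Since $\|u\|_1^2\le\mu(B)\|u\|^2$, this gives $\|u\|^2\le2s_0r^2\|Su\|^2$, and \eqref{nash} follows for $s\ge2s_0$. For $s<2s_0$ it follows from \eqref{spec} and the doubling property, with $\nu=\log_2C_0$.
\end{proof}

We say that $h\in\V$ is \emph{harmonic} in $U$ if $\langle Sh,S\varphi\rangle=0$ for every $\varphi\in\V(U)$.

\begin{lemm}\label{basic}
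Let $r_B\le r_0$.
\begin{enumerate}[\rm (a)]
\item If $u\in\V(B)$ vanishes outside $E\subseteq B$, then $\|u\|^2\le C(\mu(E)/\mu(B))^{2/\nu}r_B^2\|Su\|^2$.
\item Let $\sigma\ge0$ and $y\in\V$ satisfy $\af(y,\varphi)+\sigma\langle y,\varphi\rangle=0$ for every $\varphi\in\V(U)$. If $0\le\eta\le1$ is Lipschitz and supported in $U$, then
\[
\sigma\|\eta y\|^2+\|\eta Sy\|^2+\|S(\eta y)\|^2\le C\Lip(\eta)^2\|y\|^2_{\supp\eta}.
\]
In particular, taking $A=I$, this holds with $\sigma=0$ when $y$ is harmonic in $U$.
\item If $h$ is harmonic in $B$, then $\|h\|_{\frac12B}\le C\mu(B)^{-1/2}\int_B|h|\,d\mu$.
\item For every $\eps>0$ there is $N(\eps)$, independent of $B$, such that if $2r_B\le r_0$, then some subspace $W\subseteq L^2(B;\C^m)$ of dimension at most $N(\eps)$ satisfies
\[
\dist_{L^2(B)}(u,W)^2\le\eps\big(r_B^2\|Su\|_{2B}^2+\|u\|_{2B}^2\big),\qquad u\in\V.
\]
\end{enumerate}
\end{lemm}

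\begin{proof}
Normalize $r_B=\mu(B)=1$.

(a) Use $\|u\|_1^2\le\mu(E)\|u\|^2$ and take $s=(2C_0\mu(E))^{2/\nu}$ in \eqref{nash}.

(b) Two applications of Hypothesis \ref{hyp}(ii) give $|S(\eta^2y)-\eta^2Sy|\le2C_0\Lip(\eta)\eta|y|$. Take $\varphi=\eta^2y$ and apply Young's inequality.

(c) Let $\frac12\le a<b<1$, and let $\eta$ be equal to $1$ on $aB$ and supported in $bB$, with $\Lip(\eta)\le2/(b-a)$. By (b), and \eqref{nash} for $\eta h$ with $s$ a small multiple of $(b-a)^2$,
\[
\|h\|_{aB}^2\le\tfrac12\|h\|_{bB}^2+C(b-a)^{-\nu}\Big(\int_B|h|\,d\mu\Big)^2.
\]
Iterate this along $a_j=1-\frac12\theta^j$, where $\theta<1$ and $\theta^\nu>\frac12$.

(d) Let $H$ be the self-adjoint operator in $L^2(2B\cap\Omega;\C^m)$ associated with the form $\|Su\|^2$ on $\V(2B)$. The map $\tau_1$ is the projection onto the convex set $\{|u|\le1\}$. By Hypothesis \ref{hyp}(iii) it preserves $\V(2B)$, and $\re\langle S\tau_1u,S(u-\tau_1u)\rangle\ge0$. By Ouhabaz's criterion \cite[Theorem 2.2]{Ou}, $e^{-tH}$ is then contractive on $L^\infty$, and by duality on $L^1$. Nash's argument and \eqref{nash2} give $\|e^{-tH}\|_{L^1\to L^2}=\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-\nu/4}$. Thus the squared Hilbert--Schmidt norm of $e^{-tH}$ is at most $Ct^{-\nu/2}$, and the eigenvalues of $H$ satisfy $\lambda_k\ge C^{-1}k^{2/\nu}$. Let $W$ be spanned by the restrictions to $B$ of the first $N$ eigenfunctions. If $\eta=1$ on $B$, $\supp\eta\subseteq2B$ and $\Lip(\eta)\le2$, then $\dist_{L^2(B)}(u,W)^2\le CN^{-2/\nu}\|S(\eta u)\|^2$, and the claim follows.
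\end{proof}

Suppose that $U$ is contained in a ball of radius at most $r_0$. By (a) and the Lax--Milgram theorem, every $u\in\V$ has a unique \emph{harmonic replacement} $P_Uu$, which is harmonic in $U$ and satisfies $u-P_Uu\in\V(U)$.

\section{An $L^1$-estimate for the gradients of harmonic functions}\label{s3}

The next result takes the place of the Poincar\'e inequality.

\begin{prop}\label{flux}
There is an integer $n_1$, depending only on $C_0,\nu,m$, with the following property. Let $4r_B\le r_0$, and let $Y$ be an $n$-dimensional space of functions harmonic in $4B$, on which $\ell(h)=\int_{4B}|Sh|\,d\mu$ is a norm. Then
\[
\|h\|_{\frac14B}\le Cn^{3/2}r_B\,\mu(B)^{-1/2}\ell(h)
\]
for every $h$ in a subspace of $Y$ of codimension at most $n_1$.
\end{prop}

\begin{proof}
Normalize $r_B=\mu(B)=1$. Let $\eps\in\,]0,1[$ be a constant, independent of $n$, to be fixed in Step 3. By Auerbach's lemma, $Y$ has a basis $\hh=(h_1,\dots,h_n)$ with $\ell(h_i)=\eps/n$ and
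\begin{equation}\label{auer}
|c|\le n^{3/2}\eps^{-1}\ell(c^*\hh),\qquad c\in\C^n.
\end{equation}
In particular, $\int_{4B}|S\hh|\,d\mu\le\eps$. The argument has three steps.

\emph{Step 1.} Let $T\in\C^{n\times n}$ with $\|T\|\le1$, and let $\vv=T\hh$. We test the harmonicity of $\vv$ against $\eta\tau_s\vv$, where $0\le\eta\le1$ is $1$-Lipschitz, equals $1$ on $2B$ and vanishes outside $3B$. Hypotheses \ref{hyp}(ii)--(iii) and $|\tau_s\vv|\le s$ give
\begin{equation}\label{trunc}
\|S\tau_s\vv\|_{2B}^2\le\re\int\eta\,(S\vv,S\tau_s\vv)\,d\mu\le C_0s\int_{4B}|S\vv|\,d\mu\le C_0s\eps,\qquad s>0.
\end{equation}

\emph{Step 2.} We find a matrix $0\le T\le I$, equal to the identity on a subspace of bounded codimension, such that
\begin{equation}\label{small}
\mu(B\cap\{|T\hh|\ge1\})\le\eps.
\end{equation}
Let $\phi(r)=r^2/2$ for $r\le1$ and $\phi(r)=\frac12+\log r$ for $r>1$. For $\theta>0$, the functional
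\[
T\mapsto\int_B\phi(|T\hh|)\,d\mu-\theta\log|\det T|
\]
attains its minimum over the invertible matrices with $\|T\|\le1$. By polar decomposition we may take a minimizer with $0\le T\le I$. Put $\bm\omega=\tau_1(T\hh)$, and let $\Gamma=(\langle\omega_i,\omega_j\rangle_B)_{i,j}$ be its Gram matrix. Note that $\tr\Gamma\le1$.

If $\Pi$ is an orthogonal projection of $\C^n$, the derivative of the functional along $(I+t\Pi)T$ at $t=0$ is $\tr(\Pi\Gamma)-\theta\rank\Pi$. Small negative values of $t$ are always allowed, so $\Gamma\le\theta I$. If $\Pi$ is the spectral projection of $T$ for the eigenvalues smaller than $1$, then small positive values are allowed too, so $\theta\rank\Pi\le\tr\Gamma\le1$. Hence $\{c:Tc=c\}$ has codimension at most $1/\theta$.

Let $W$ be given by Lemma \ref{basic}(d) with a parameter $\eps'$. For a unit vector $w\in W$ we have $\sum_i|\langle\omega_i,w\rangle_B|^2\le\|\Gamma\|\le\theta$. Splitting each $\omega_i$ along $W$ and its orthogonal complement, and using \eqref{trunc} and $|\bm\omega|\le1$, we get
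\[
\|\bm\omega\|_B^2\le N(\eps')\theta+\eps'\big(\|S\bm\omega\|_{2B}^2+\|\bm\omega\|_{2B}^2\big)\le N(\eps')\theta+2C_0\eps'.
\]
The choices $\eps'=\eps/(4C_0)$ and $\theta=\eps/(2N(\eps'))$ give \eqref{small}. We take $n_1=\lceil1/\theta\rceil$.

\emph{Step 3.} Let $\vv=T\hh$, $a_j=\frac12+\frac1{2(j+1)}$ and $m_j=\mu(a_jB\cap\{|\vv|\ge2^j\})$ for $j\ge0$. Choose $0\le\eta_j\le1$, equal to $1$ on $a_{j+1}B$ and supported in $a_jB$, with $\Lip(\eta_j)\le C(j+1)^2$. The tuple $\vv_j=\eta_j(\tau_{2^{j+1}}\vv-\tau_{2^j}\vv)$ belongs to $\V(B)^n$ and vanishes outside a set of measure $m_j$. Its modulus is at most $2^j$, with equality on a set of measure at least $m_{j+1}$. By Lemma \ref{basic}(a), applied to each entry, and by \eqref{trunc},
\[
4^jm_{j+1}\le\|\vv_j\|^2\le Cm_j^{2/\nu}\|S\vv_j\|^2\le Cm_j^{2/\nu}\big(2^j\eps+(j+1)^44^jm_j\big).
\]
Therefore $m_j\le2^{-j}\eps$ implies
\begin{equation}\label{DG}
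m_{j+1}\le C(j+1)^4(2^{-j}\eps)^{1+2/\nu}.
\end{equation}
We fix $\eps$ so small that the right-hand side is at most $2^{-j-1}\eps$ for every $j$. As $m_0\le\eps$ by \eqref{small}, induction shows that \eqref{DG} holds for every $j$. Thus $\sum_j2^jm_j\le C$, and so $\int_{\frac12B}|\vv|\,d\mu\le C$.

If $Tc=c$, then $|c^*\hh|=|c^*\vv|\le|c||\vv|$. Lemma \ref{basic}(c) gives $\|c^*\hh\|_{\frac14B}\le C|c|$, and we conclude by \eqref{auer}.
\end{proof}

\begin{thm}\label{key}
There is an integer $n$, depending only on $C_0,\nu,m$, such that for every $\delta>0$ there is $\Lambda=\Lambda(\delta,C_0,\nu,m)\ge16$ with the following property. If $\Lambda r_B\le r_0$ and $\hh$ is an $n$-tuple of functions harmonic in $\Lambda B$, then some unit vector $c\in\C^n$ satisfies
\[
\Big(\fint_{3B}|Sc^*\hh|^2d\mu\Big)^{1/2}\le\delta\fint_{\Lambda B}|Sc^*\hh|\,d\mu.
\]
\end{thm}

\begin{proof}
Let $\Lambda=4^{j+3}$, $B_i=4^iB$ and $\vartheta=(32C_0^2)^{-1}$. By Lemma \ref{basic}(b) and (d), there is $N=N(C_0,\nu,m)$ such that, for each $i\le j$, the functions harmonic in $\Lambda B$ satisfy
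\begin{equation}\label{onestep}
\|h\|_{B_i}^2\le\vartheta^2\|h\|_{B_{i+1}}^2
\end{equation}
on a subspace of codimension at most $N$. We set $n=n_1+2N$.

We may assume that $Sc^*\hh$ does not vanish a.e. in $\Lambda B$ for any $c\ne0$, since otherwise there is nothing to prove. Proposition \ref{flux}, applied to $\frac\Lambda4B$, gives a $2N$-dimensional subspace $Y$ of the span of $\hh$ on which
\[
\|h\|_{B_{j+1}}^2\le Cn^3\Lambda^2r_B^2\,\mu(\Lambda B)\Big(\fint_{\Lambda B}|Sh|\,d\mu\Big)^2.
\]
Let $\Delta_i$ be the Gram determinant in $L^2(B_i)$ of a fixed basis of $Y$. By \eqref{onestep}, the inequality $\|h\|_{B_i}\le\|h\|_{B_{i+1}}$ and the min-max principle, $\Delta_i\le\vartheta^{2N}\Delta_{i+1}$. Hence $\Delta_1\le\vartheta^{2Nj}\Delta_{j+1}$, and some nonzero $h\in Y$ satisfies $\|h\|_{4B}^2\le\vartheta^j\|h\|_{B_{j+1}}^2$. Since $\Lambda^2\mu(\Lambda B)\le C(16C_0^2)^j\mu(B)$, Lemma \ref{basic}(b) yields
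\[
\fint_{3B}|Sh|^2d\mu\le\frac{C\|h\|_{4B}^2}{r_B^2\mu(B)}\le Cn^32^{-j}\Big(\fint_{\Lambda B}|Sh|\,d\mu\Big)^2.
\]
It remains to take $j$ large.
\end{proof}

\section{Finite-dimensional approximation of harmonic replacements}\label{s4}

From now on $n$ is the integer of Theorem \ref{key}, and $\Lambda$ corresponds to $\delta=\frac12C_0^{-2}(6n)^{-n}$.

We call a finite family $\mathcal B$ of balls, with radii at most $r_0/(100\Lambda)$, \emph{admissible} if there are open sets
\[
2B\subseteq I_B\subseteq3B,\qquad\Lambda B\subseteq O_B\subseteq2\Lambda B\qquad(B\in\mathcal B)
\]
which are the vertices of a rooted forest with the following properties:
\begin{itemize}
\item $I_B$ is a child of $O_B$;
\item the children of a vertex are pairwise disjoint subsets of it, and the roots are pairwise disjoint;
\item if $O_{B'}$ is a child of $I_B$ or of $O_B$, then $r_{B'}\le r_B/4$.
\end{itemize}
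Such families are constructed in Lemma \ref{forest}. In this section we fix one of them. We write $R\succeq U$ if $R$ is the vertex $U$ or one of its ancestors. Sums over $U'$ run over the children of $U$. For a quantity $F_U$ indexed by the vertices we set
\[
\partial F_U=F_U-\sum_{U'}F_{U'},
\]
so that $\sum_U\partial F_U$ is the sum of $F_U$ over the roots.

\begin{lemm}\label{tele}
Let $E_U\subseteq\V$ be finite-dimensional spaces such that $E_U\subseteq E_{U'}$ for every child $U'$ of $U$. Let $p_U$ be nonnegative Hermitian forms on $E_U$ with $\partial p_U\ge0$, and let $G\ge0$ be a bounded measurable matrix-valued function. For $u\in\V$, let $b_U$ attain the minimum
\[
e_U(u)=\min_{b\in E_U}\big\{\langle GS(u-b),S(u-b)\rangle_U+p_U(b)\big\}.
\]
Then $e_U(u)\le\langle GSu,Su\rangle_U$ and
\[
\partial e_U(u)\ge\partial p_U(b_U)+\sum_{U'}\big\{\langle GS(b_U-b_{U'}),S(b_U-b_{U'})\rangle_{U'}+p_{U'}(b_U-b_{U'})\big\}.
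\]
\end{lemm}

\begin{proof}
For the first claim take $b=0$. Let $\mathcal E_U(b)$ be the functional being minimized. The children are disjoint, so $\mathcal E_U(b_U)\ge\partial p_U(b_U)+\sum_{U'}\mathcal E_{U'}(b_U)$. Since $b_U\in E_{U'}$ and $\mathcal E_{U'}$ is quadratic with minimum at $b_{U'}$, the difference $\mathcal E_{U'}(b_U)-e_{U'}(u)$ equals the term in braces in the second claim.
\end{proof}

We now define our Bellman function. For a vector-valued $g\in L^2(U)$ and for $\uu\in\V^n$, let
\[
\psi_U(g)=\|g\|_U^2-\frac{\mu(U)}2\Big(\fint_U|g|\,d\mu\Big)^2,\qquad
\Psi_U(\uu)=\sum_{k=1}^n\ \min_{\rank\Pi=k}\psi_U(\Pi S\uu),
\]
where $\Pi$ runs over the orthogonal projections of $\C^n$. Note that $\frac12\|g\|_U^2\le\psi_U(g)\le\|g\|_U^2$.

\begin{lemm}\label{bell}
\begin{enumerate}[\rm (a)]
\item $\partial\Psi_U\ge0$ for every vertex $U$.
\item If $\bm\xi$ is a centred Gaussian vector in a finite-dimensional subspace of $\V^n$, then $\E\Psi_U(\uu+\bm\xi)\le\Psi_U(\uu)+n\,\E\|S\bm\xi\|_U^2$.
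\item If $\hh\in\V^n$ is harmonic in $O_B$, then $\min_{|c|=1}\|Sc^*\hh\|_{I_B}^2\le\partial\Psi_{O_B}(\hh)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) The children of $U$ and the rest of $U$ form a partition $(U_i)$, from which we discard a null set. We have
\begin{equation}\label{split}
\psi_U(g)=\sum_i\psi_{U_i}(g)+\frac12\sum_i\mu(U_i)\Big(\fint_{U_i}|g|\,d\mu-\fint_U|g|\,d\mu\Big)^2.
\end{equation}
Apply this to $g=\Pi S\uu$, where $\Pi$ is an optimal projection of rank $k$ for $U$, and sum over $k$.

(b) Keep the projections which are optimal for $\uu$. Adding $\bm\xi$ raises the mean of the first term of $\psi_U$ by at most $\E\|S\bm\xi\|_U^2$. By Jensen's inequality it does not lower the mean of the squared $L^1$-norm.

(c) Write $I=I_B$ and $O=O_B$, and consider the seminorms
\[
N_I(c)=\Big(\fint_I|Sc^*\hh|^2d\mu\Big)^{1/2},\qquad N_O(c)=\fint_O|Sc^*\hh|\,d\mu.
\]
Let $\sigma_1^2\le\dots\le\sigma_n^2$ be the eigenvalues of the form $N_I^2$, and suppose by contradiction that $\partial\Psi_O(\hh)<\mu(I)\sigma_1^2$. Let $\Pi_k$ be an optimal projection of rank $k$ for $O$, and let $g_k=\Pi_kS\hh$. The $k$-th minimum in $\Psi_I(\hh)$ is at most $k\sigma_k^2\mu(I)$. Hence \eqref{split} gives
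\[
\psi_I(g_k)\le(k+1)\sigma_k^2\mu(I),\qquad\Big|\fint_I|g_k|\,d\mu-\fint_O|g_k|\,d\mu\Big|\le\sqrt2\,\sigma_1.
\]
For every unit vector $c$ in the range of $\Pi_k$ it follows that $N_I(c)\le2\sqrt n\,\sigma_k$ and $N_O(c)\le4\sqrt n\,\sigma_k$.

By John's theorem there is a Hilbert norm $J$ on $\C^n$ with $N_I+N_O\le J\le\sqrt n(N_I+N_O)$. By the min-max principle, the $k$-th smallest eigenvalue of $J^2$ is at most $(6n\sigma_k)^2$. Thus the product of the eigenvalues of $J^2$ relative to $N_I^2$ is at most $(6n)^{2n}$. All of them are at least $1$, and so
\[
N_O\le J\le(6n)^nN_I\quad\text{on }\C^n.
\]
On the other hand, Theorem \ref{key} and the doubling property give a unit vector $c$ with $N_I(c)\le C_0^2\delta N_O(c)=\frac12(6n)^{-n}N_O(c)$. Then $N_I(c)=0$, which contradicts $\sigma_1>0$.
\end{proof}

The next theorem says that, outside a bounded number of directions which do not depend on $u$, the energies of the harmonic replacements of $u$ are dominated by the terms of a telescoping sum.

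\begin{thm}\label{dorr}
Let $\mathcal F\subseteq\V$ be finite-dimensional. There are Hermitian forms $M_U$ on $\mathcal F$, with $0\le M_U(u)\le\|Su\|_U^2$ and $\partial M_U\ge0$, such that for each $B\in\mathcal B$
\[
\|SP_{I_B}u\|_{I_B}^2\le C\,\partial M_{O_B}(u)
\]
for every $u$ in a subspace of $\mathcal F$ of codimension at most $2n$.
\end{thm}

\begin{proof}
Let $E_U$ be the span of the functions $P_Ru$ with $u\in\mathcal F$ and $R\succeq U$. Its elements are harmonic in $U$. Let $K_B=\{Sh|_{I_B}:h\in E_{O_B}\}$, a finite-dimensional subspace of $L^2(I_B;\C^M)$. Let $\mathcal P_B$ be the compact convex set of the operators $T_B$ on $K_B$ with $0\le T_B\le1$ and $\tr T_B\le n$. For $T_B\in\mathcal P_B$ we put $Q_B(h)=\langle(1-T_B)Sh,Sh\rangle_{I_B}$.

\emph{Step 1.} For each vertex $R$, take finitely many functions $h_{R,a}\in E_R$. We claim that
\begin{equation}\label{dual}
\sum_{B\in\mathcal B}\alpha_B\le\pi n^4\sum_{R,a}\|Sh_{R,a}\|_R^2,\qquad\text{where }\ \alpha_B=\min_{T_B\in\mathcal P_B}\sum_{R\succeq O_B}\sum_aQ_B(h_{R,a}).
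\end{equation}
Let $\gamma_{R,a,i}$ be independent standard complex Gaussian variables, and define the random tuples
\[
\bm\xi_R=\Big(\sum_a\gamma_{R,a,i}h_{R,a}\Big)_{i=1}^n,\qquad\hh_U=\sum_{R\succeq U}\bm\xi_R.
\]
The tuple $\hh_U-\bm\xi_U$ is independent of $\bm\xi_U$. It is the tuple attached to the parent of $U$, or zero if $U$ is a root. By Lemma \ref{bell}(b),
\begin{equation}\label{budget}
\E\sum_U\partial\Psi_U(\hh_U)=\sum_U\E\big[\Psi_U(\hh_U)-\Psi_U(\hh_U-\bm\xi_U)\big]\le n^2\sum_{R,a}\|Sh_{R,a}\|_R^2.
\end{equation}

Fix $B$ with $\alpha_B>0$. The entries of $S\hh_{O_B}$, restricted to $I_B$, are independent Gaussian vectors in $K_B$. Let $d_i$ be the distance of the $i$-th one from the span of the others, and let $s_B=\min_{|c|=1}\|Sc^*\hh_{O_B}\|_{I_B}$. Since $|c_i|d_i\le\|Sc^*\hh_{O_B}\|_{I_B}$, we have $s_B^{-1}\le\sum_id_i^{-1}$. Given the other entries, $d_i^2$ is distributed as $\sum_l\beta_l|\gamma_l|^2$, with independent standard complex Gaussian $\gamma_l$ and $\beta_l\ge0$. Moreover $\sum_l\beta_l\ge\alpha_B$, because the orthogonal projection onto the span of the other entries belongs to $\mathcal P_B$. By the convexity of $x\mapsto x^{-1/2}$ and $\E|\gamma_l|^{-1}=\sqrt\pi$, we get $\E d_i^{-1}\le(\pi/\alpha_B)^{1/2}$. Therefore
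\[
\E s_B^2\ge(\E s_B^{-1})^{-2}\ge\frac{\alpha_B}{\pi n^2}.
\]
Together with Lemma \ref{bell}(a), (c) and \eqref{budget}, this proves \eqref{dual}.

\emph{Step 2.} The expression
\[
\sum_B\sum_{R\succeq O_B}\sum_aQ_B(h_{R,a})-\pi n^4\sum_{R,a}\|Sh_{R,a}\|_R^2
\]
is affine in $(T_B)\in\prod_B\mathcal P_B$. It is linear in the tensors $\big(\sum_ah_{R,a}\otimes\overline{h_{R,a}}\big)_R$, which form a convex cone. By \eqref{dual} and the minimax theorem \cite{Si}, one choice of $(T_B)$ makes it nonpositive on the whole cone. We fix this choice. Taking a single function $h$ at a single vertex $U$, we obtain
\begin{equation}\label{test}
p_U(h):=\sum_{B:\,U\succeq O_B}Q_B(h)\le\pi n^4\|Sh\|_U^2,\qquad h\in E_U.
\end{equation}
Clearly $\partial p_{O_B}=Q_B$ and $\partial p_{I_B}=0$.

\emph{Step 3.} Let $M_U=e_U$ be given by Lemma \ref{tele} for these $E_U$ and $p_U$, with $G$ the identity. The minimizers, which we call $h_U$, can be chosen to depend linearly on $u\in\mathcal F$. Thus $M_U$ is a Hermitian form with $0\le M_U(u)\le\|Su\|_U^2$ and $\partial M_U\ge0$. For $I=I_B$ and $O=O_B$ the lemma gives
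\[
\partial M_O(u)\ge Q_B(h_O)+\|S(h_O-h_I)\|_I^2.
\]
The operator $T_B$ has at most $2n$ eigenvalues larger than $\frac12$. Suppose that $Sh_O|_I$ is orthogonal to the corresponding eigenvectors, which amounts to at most $2n$ linear conditions on $u$. Then $\|Sh_O\|_I^2\le2Q_B(h_O)$, and hence $\|Sh_I\|_I^2\le4\,\partial M_O(u)$.

Finally, we test the Euler equation of $h_I$ against $P_Iu\in E_I$. Using $u-P_Iu\in\V(I)$ and \eqref{test}, we find
\begin{align*}
\|SP_Iu\|_I^2=\langle Su,SP_Iu\rangle_I&=\langle Sh_I,SP_Iu\rangle_I+p_I(h_I,P_Iu)\\
&\le(1+\pi n^4)\|Sh_I\|_I\|SP_Iu\|_I,
\end{align*}
and the assertion follows.
\end{proof}

\section{The square root estimate}\label{s5}

The passage from Hermitian to general coefficients rests on the following lemma.

\begin{lemm}\label{extra}
Let $Z$ be a finite-dimensional Hilbert space, $Z_0$ a subspace of dimension at most $N$, and $p\le\|\cdot\|$ a seminorm on $Z$. Let $G(z)$ be an operator-valued polynomial of degree at most $2$, and $x(z)$ a $Z$-valued polynomial of degree at most $1$. Let $z_0,\dots,z_{2N+2}\in\C$ be distinct points with $\re G(z_j)\ge\lambda^{-1}$ and $\|G(z_j)\|\le\lambda$, and put $\xi_j=G(z_j)^{-1}x(z_j)$. Then
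\[
p(\xi_0)\le C'\sum_{j=1}^{2N+2}\big(p(\xi_j)+\dist(\xi_j,Z_0)\big),
\]
where $C'$ depends only on $N$, $\lambda$ and the points $z_j$.
\end{lemm}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $Z_0$. Let $G_0(z)=\Pi G(z)|_{Z_0}$, $D(z)=\det G_0(z)$ and $\zeta(z)=G_0(z)^{-1}\Pi x(z)$. (If $Z_0=\{0\}$, let $D=1$ and $\zeta=0$.) By Cramer's rule, $D\zeta$ and $D(x-G\zeta)$ are polynomials of degree at most $2N+1$. Moreover $\lambda^{-N}\le|D(z_j)|\le\lambda^N$ for every $j$. By Lagrange interpolation at $z_1,\dots,z_{2N+2}$, the vectors $\zeta(z_0)$ and $(x-G\zeta)(z_0)$ are linear combinations, with bounded coefficients, of the values of $\zeta$ and of $x-G\zeta$ at those points.

For every $j$, the norm of $(x-G\zeta)(z_j)=G(z_j)(\xi_j-\zeta(z_j))$ is comparable to $\|\xi_j-\zeta(z_j)\|$. The latter is at most $\lambda^2\dist(\xi_j,Z_0)$ by C\'ea's lemma. It remains to use $|p(\xi_j)-p(\zeta(z_j))|\le\|\xi_j-\zeta(z_j)\|$ for $j=0,\dots,2N+2$.
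\end{proof}

\begin{thm}\label{main}
Under Hypotheses $\ref{hyp}$, $D(\sqrt L)=\V$ and
\[
C^{-1}\big(\|Su\|+r_0^{-1}\|u\|\big)\le\|\sqrt Lu\|+r_0^{-1}\|u\|\le C\big(\|Su\|+r_0^{-1}\|u\|\big),\qquad u\in\V,
\]
where $C$ depends only on $C_0,\nu,\kappa,m$, and $r_0^{-1}=0$ if $r_0=\infty$.
\end{thm}

\begin{proof}
Fix $u\in\V$. Let $K\ge1$ be a constant, to be chosen in Step 4. In Steps 1--3 we work with a fixed admissible family $\mathcal B$, and the constants may depend on $K$.

\emph{Step 1.} Set $t_{I_B}=r_B/K$ and $t_{O_B}=2r_B/K$, so that $t_{U'}\le t_U/2$ for every child $U'$ of $U$. Let $w_U\in\V(U)$ solve
\begin{equation}\label{local}
\af(w_U,\varphi)+t_U^{-2}\langle w_U,\varphi\rangle=\af(u,\varphi),\qquad\varphi\in\V(U).
\end{equation}
Our goal in Steps 1--3 is the estimate
\begin{equation}\label{goal}
\sum_{B\in\mathcal B}t_{I_B}^{-2}\|w_{I_B}\|^2\le C\|Su\|^2.
\end{equation}

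Let $E_U$ be the span of the functions $u-w_R$ with $R\succeq U$. By \eqref{local} and Remark \ref{rem}(i), for each $b\in E_U$ there is a unique function in $L^2(U\cap\Omega;\C^m)$, which we denote by $Lb$, such that $\af(b,\varphi)=\langle Lb,\varphi\rangle_U$ for every $\varphi\in\V(U)$. This notation is consistent with restriction to the children of $U$, and $L(u-w_U)=t_U^{-2}w_U$ in $U$.

Let $M_U$ be the forms given by Theorem \ref{dorr} for $\mathcal F=\sum_UE_U$. For $B\in\mathcal B$, writing $I=I_B$ and $O=O_B$, we define Hilbert seminorms on $E_I$ and on $E_O$ respectively by
\[
q_B(b)^2=\|Sb\|_I^2+t_I^2\|Lb\|_I^2,\qquad N_B(b)^2=t_O^2\|Lb\|_O^2+\partial M_O(b).
\]
Let $b\in E_O$ and $v=b-P_Ib\in\V(I)$. Then $\af(v,v)=\langle Lb,v\rangle_I-\af(P_Ib,v)$, and Lemma \ref{basic}(a) gives $\|Sv\|\le C(t_I\|Lb\|_I+\|SP_Ib\|_I)$. By Theorem \ref{dorr}, it follows that $q_B\le CN_B$ on a subspace $Y\subseteq E_O$ of codimension at most $2n$. Let $Z_B$ be a complement of $Y$ in $E_O$ which is $N_B$-orthogonal to $Y$. Then $\dim Z_B\le2n$. If $b=y+y'$ with $y\in Y$ and $y'\in Z_B$, then $q_B(y)\le CN_B(y)\le CN_B(b)$. Hence
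\begin{equation}\label{near}
\dist_{q_B}(b,Z_B)\le CN_B(b),\qquad b\in E_O.
\end{equation}

\emph{Step 2.} Write $A=A_1+iA_2$ with $A_1$ and $A_2$ Hermitian, and let $A_z=A_1+zA_2$. Then $A_{-i}=A^*$. For real $z$ with $|z|\le\kappa^2/2$, the matrix $A_z$ is Hermitian and $A_z\ge\kappa/2$. For such $z$ we apply Lemma \ref{tele} with
\[
G=A_z,\qquad p_U(b)=t_U^2\|Lb\|_U^2+(1+z^2)M_U(b),
\]
and we call $b_U^z$ the minimizers. Note that $\partial p_U(b)\ge\frac34t_U^2\|Lb\|_U^2+\partial M_U(b)$. Since the roots are disjoint, summation over all the vertices gives
\[
\sum_{B\in\mathcal B}\big\{N_B(b^z_{O_B})^2+q_B(b^z_{O_B}-b^z_{I_B})^2\big\}\le C\|Su\|^2.
\]
By \eqref{near} and the triangle inequality,
\begin{equation}\label{real}
\sum_{B\in\mathcal B}\big\{t_{I_B}^2\|Lb^z_{I_B}\|_{I_B}^2+\dist_{q_B}(b^z_{I_B},Z_B)^2\big\}\le C\|Su\|^2.
\end{equation}

\emph{Step 3.} Fix $B$ and let $I=I_B$. Let $Z$ be the quotient of $E_I$ by the null space of $q_B$, with norm $q_B$. For $z\in\C$, consider the problem of finding $b\in Z$ such that
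\begin{equation}\label{gal}
\langle A_zSb,Sb'\rangle_I+t_I^2\langle Lb,Lb'\rangle_I+(1+z^2)M_I(b,b')=\langle A_zSu,Sb'\rangle_I,\qquad b'\in Z.
\end{equation}
It has the form $G(z)b=x(z)$, with $G$ quadratic and $x$ affine in $z$. As $0\le M_I\le q_B^2$, the operator $G(z)$ is bounded and coercive, with constants depending only on $\kappa$, both for $z\in[-\kappa^2/2,\kappa^2/2]$ and for $z=-i$.

For real $z$ in this interval, \eqref{gal} is the Euler equation of $b_I^z$. For $z=-i$ the term containing $M_I$ vanishes, and the solution is $b=u-w_I$. Indeed, since $w_I\in\V(I)$,
\[
\langle A^*S(u-b),Sb'\rangle_I=\overline{\af(b',w_I)}=\langle w_I,Lb'\rangle_I=t_I^2\langle Lb,Lb'\rangle_I.
\]
We apply Lemma \ref{extra} with $N=2n$, with $Z_0$ the image of $Z_B$ in $Z$, and with $p(b)=t_I\|Lb\|_I$. We take $z_0=-i$, and equally spaced points $z_1,\dots,z_{4n+2}$ in $[-\kappa^2/2,\kappa^2/2]$. This yields
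\[
t_I^{-2}\|w_I\|^2\le C\sum_{j=1}^{4n+2}\big\{t_I^2\|Lb_I^{z_j}\|_I^2+\dist_{q_B}(b_I^{z_j},Z_B)^2\big\}.
\]
Summing over $B$ and using \eqref{real}, we obtain \eqref{goal}.

\emph{Step 4.} For each integer $k$ with $2^k\le r_0/(100\Lambda)$, let $\mathcal N_k$ be the family of the balls of radius $2^k$ centred at the points of a maximal $2^k$-separated set. These balls cover $X$, and their doubles have overlap at most $N_0=N_0(C_0)$. Let $t_k=2^k/K$ and
\[
w_k=u-(1+t_k^2L)^{-1}u=t_k^2L(1+t_k^2L)^{-1}u.
\]
Then $\af(w_k,\varphi)+t_k^{-2}\langle w_k,\varphi\rangle=\af(u,\varphi)$ for every $\varphi\in\V$.

Suppose that $B\in\mathcal N_k$ belongs to an admissible family. By \eqref{local}, Lemma \ref{basic}(b) applies to $y=w_k-w_{I_B}$ in $2B$ with $\sigma=t_k^{-2}$, and bounds $\|y\|_B$ by a multiple of $K^{-1}\|y\|_{2B}$. Hence
\[
\|w_k\|_B^2\le C_1\|w_{I_B}\|^2+C_1K^{-2}\|w_k\|_{2B}^2,
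\]
where $C_1$ depends only on $C_0$ and $\kappa$. We now fix $K$ so that $C_1K^{-2}N_0\le\frac12$.

Let $\mathcal K$ be a finite set of indices $k$, and let $\mathcal N$ be a finite subfamily of $\bigcup_{k\in\mathcal K}\mathcal N_k$. By Lemma \ref{forest}, $\mathcal N$ splits into a bounded number of admissible families. Applying \eqref{goal} to each of them, we get
\[
\sum_{k\in\mathcal K}t_k^{-2}\sum_{B\in\mathcal N\cap\mathcal N_k}\|w_k\|_B^2\le C\|Su\|^2+\frac12\sum_{k\in\mathcal K}t_k^{-2}\|w_k\|^2.
\]
We let $\mathcal N$ exhaust $\bigcup_{k\in\mathcal K}\mathcal N_k$, absorb the last sum, which is finite, and then enlarge $\mathcal K$. This gives
\begin{equation}\label{sq}
\sum_k\|t_kL(1+t_k^2L)^{-1}u\|^2\le C\|Su\|^2.
\end{equation}

\emph{Step 5.} The operators $(1+t_k^2L)(1+t^2L)^{-1}$ are uniformly bounded for $t\in[t_k/2,t_k]$, and $\|tL(1+t^2L)^{-1}\|\le2/t$ for every $t>0$. So \eqref{sq} and Theorem \ref{mci} imply
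\[
\|\sqrt Lu\|\le C\big(\|Su\|+r_0^{-1}\|u\|\big),\qquad u\in D(L).
\]
Since $D(L)$ is dense in $\V$, we have $\V\subseteq D(\sqrt L)$, and the estimate extends to $\V$. The same is true for $L^*$, which is associated with $A^*$. Therefore, for $u\in D(L)$,
\[
\kappa\|Su\|^2\le|\langle\sqrt Lu,\sqrt{L^*}u\rangle|\le C\|\sqrt Lu\|\big(\|Su\|+r_0^{-1}\|u\|\big),
\]
whence $\|Su\|\le C(\|\sqrt Lu\|+r_0^{-1}\|u\|)$. As $D(L)$ is a core for $\sqrt L$ and $S$ is closed, it follows that $D(\sqrt L)\subseteq\V$, with the same estimate.
\end{proof}

Combining Theorem \ref{main} with Proposition \ref{kernel}, we obtain the result announced in the introduction.

\begin{coro}\label{cor}
Assume Hypotheses $\ref{hyp}(i)$--$(iii)$ and $(v)$. Let $X$ be connected with $r_0\le\diam X$, and let the kernel of $e^{-tS^*S}$ satisfy \eqref{UE} for $0<t\le r_0^2$. Then the conclusion of Theorem $\ref{main}$ holds. In particular, \eqref{kato-intro} holds if $r_0=\infty$.
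\end{coro}

\begin{rmk}
The proof uses the pointwise ellipticity of $A$, and not only a G\aa rding inequality. It also requires $\mu$ to be doubling in a metric adapted to $S$. We make no claim when either condition fails.
\end{rmk}

\section{Examples}\label{s6}

\subsection{Strongly coupled systems with unbounded coefficients}
Let $\Omega\subseteq\R^d$ be open, and let the coefficients of \eqref{sys} satisfy \cite[Hypotheses 2.5]{ALM}. In particular, $Q$ and $V$ are real and locally bounded, $Q$ is symmetric and locally uniformly positive, and $V_S\ge v_0>0$. We set
\[
Su=(Q^{1/2}\nabla u_1,\dots,Q^{1/2}\nabla u_m,V_S^{1/2}u)\quad\text{in }\Omega,
\]
where $u_1,\dots,u_m$ now denote the components of $u$. Let $D_{Q,V}$ be the Hilbert space of the functions $u\in W^{1,2}_{\rm loc}(\Omega;\C^m)$ with $Su\in L^2$.

We let $\V$ be the closure in $D_{Q,V}$ of one of the following spaces:
\begin{itemize}
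\item the functions with compact support in $\Omega$ (Dirichlet conditions);
\item the functions whose support lies at positive distance from a given closed set $\Gamma\subseteq\partial\Omega$ (mixed conditions, or Neumann conditions if $\Gamma=\emptyset$).
\end{itemize}
Let $\mathcal A_\V$ be the corresponding realization of \eqref{sys}. With the constants $\gamma,C_\gamma,\kappa_B,\kappa_C,\kappa_W$ of \cite{ALM}, put $\omega=C_\gamma/\gamma$.

\begin{coro}\label{ALMcor}
Assume that $c\,q^2I\le Q\le q^2I$ in $\Omega$, where $c>0$ and $q$ is a positive Lipschitz function on $\R^d$. Assume also that
\begin{equation}\label{nashO}
\|u\|^{2+4/d}\le C\big(\|\nabla u\|_\Omega^2+\|u/q\|^2\big)\|u\|_1^{4/d}
\end{equation}
for every $u\in\V$ with bounded support. Then $D(\sqrt{\mathcal A_\V+\omega})=\V$, with equivalent norms.
\end{coro}

\begin{proof}
We check Hypotheses \ref{hyp} on $X=\R^d$, with the Lebesgue measure and the metric $\rho$ whose length element is $|dx|/q$. For $r\le r_0$ small, the ball $B(x,r)$ lies between the Euclidean balls of radii $rq(x)/2$ and $2rq(x)$, and $q\simeq q(x)$ on it. This gives (i). Since $\|u\|^2\le v_0^{-1}\|Su\|^2$, it also turns \eqref{nashO} into \eqref{nash2} with $\nu=d$, which gives (iv).

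In $D_{Q,V}$, property (ii) follows from the product rule and from $q|\nabla\eta|\le\Lip(\eta)$. As for (iii), we have $S\tau_s\uu=S\uu$ a.e. on $\{|\uu|\le s\}$. On $\{|\uu|>s\}$, every directional derivative of $\tau_s\uu$ is $s/|\uu|$ times the projection of the same derivative of $\uu$ onto the real orthogonal complement of $\uu$. The zero-order part of $S\uu$ is just multiplied by $s/|\uu|$. This proves the inequality in (iii). Neither operation enlarges supports, so both preserve $\V$, by approximation and weak compactness.

Finally, $Su(x)$ is the image of $(\nabla u(x),u(x))$ under a linear isomorphism. So the integrand of the form of $\mathcal A_\V+\omega$ can be written as $(ASu,Sv)$. The assumptions of \cite{ALM} say that $A$ is bounded and that
\[
\re(ASu,Su)\ge a^2-(\kappa_B+\kappa_C)ab+(\gamma^{-1}-\kappa_W)b^2,
\]
where $a=|Q^{1/2}\nabla u|$ and $b^2=\gamma(V_Su,u)+C_\gamma|u|^2$, and where the right-hand side is a positive definite quadratic form in $(a,b)$. Hence (v) holds, with $A=I$ outside $\Omega$, and Theorem \ref{main} applies.
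\end{proof}

The potential is thus subject to no condition of growth or regularity, the first-order coefficients may be as large as $qV_S^{1/2}$, and the diffusion may grow quadratically. Under Dirichlet conditions, \eqref{nashO} always holds.

\subsection{Neumann conditions without the extension property}
Let $Q$ be bounded and uniformly elliptic, so that $q$ can be taken constant. If $d\ge3$, H\"older's inequality shows that \eqref{nashO} holds, for every choice of $\Gamma$, as soon as
\[
W^{1,2}(\Omega)\hookrightarrow L^{2d/(d-2)}(\Omega).
\]
This is the case for all open sets with the cone property \cite{AF} and for all bounded John domains \cite{Bo}.

In every dimension, \eqref{nashO} holds if $\Omega$ is covered, up to a null set, by finitely many bounded Lipschitz domains contained in it. For instance, one may take
\[
\Omega=\,]-1,1[^d\,\setminus\,(F\times\{0\}),
\]
where $F\subseteq\R^{d-1}$ is an arbitrary closed set. In general such a domain admits no extension operator. When the crack has a sequence of very small holes, the Poincar\'e inequality fails even in the inner metric.

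\subsection{Manifolds and vector bundles}
Let $X$ be a complete, connected, noncompact Riemannian manifold, with doubling volume, whose heat kernel satisfies \eqref{UE} for every $t>0$. Let $\nabla$ be a metric connection on a Hermitian vector bundle of rank $m$, which we trivialize by a measurable orthonormal frame. Take $S=\nabla$ with its maximal domain in $L^2$.

Properties (ii) and (iii) are checked as above, using $d|\uu|=\re(\nabla\uu,\uu)/|\uu|$. Property (iv) holds for scalar functions by Proposition \ref{kernel}, and it passes to sections because $|d|u||\le|\nabla u|$. Therefore
\[
\|\sqrt{\nabla^*A\nabla}\,u\|\simeq\|\nabla u\|,
\]
with constants which do not depend on the curvature of the manifold or of the bundle.

The same conclusion holds on every properly embedded minimal submanifold of $\R^N$ of dimension $d\ge3$ with Euclidean volume growth. Here $\rho$ is the Euclidean distance. Property (i) follows from the monotonicity formula, and (iv) from the Sobolev inequality of Michael and Simon \cite{MS}. In contrast with \cite{Mor}, no bound on the second fundamental form is required.

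\appendix
\section{A covering lemma}

The construction below is of a standard type in the theory of dyadic cubes.

\begin{lemm}\label{forest}
Every finite subfamily of the family $\bigcup_k\mathcal N_k$, defined in Step 4 of the proof of Theorem $\ref{main}$, splits into at most $J$ admissible families, where $J$ depends only on $C_0$ and $\Lambda$.
\end{lemm}

\begin{proof}
By the doubling property, the centre of a ball of $\mathcal N_k$ lies within distance $4\Lambda2^k$ of a bounded number of other centres of $\mathcal N_k$. We colour the balls so that two such balls have different colours. We also sort the indices $k$ by their residues modulo an integer $p$ with $2^p\ge4\Lambda$. In each of the resulting families, two distinct balls with $r_{B'}\le r_B$ either satisfy $4\Lambda r_{B'}\le r_B$, or have the same radius and satisfy $2\Lambda B\cap2\Lambda B'=\emptyset$.

Within one family, proceeding by increasing radius, we define for $\lambda\in\{2,\Lambda\}$
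\[
U_\lambda(B)=\lambda B\cup\bigcup\{O_{B'}:\ r_{B'}<r_B,\ O_{B'}\cap\lambda B\ne\emptyset\},
\]
and we set $I_B=U_2(B)$ and $O_B=U_\Lambda(B)$. By induction, $\diam O_{B'}\le4\Lambda r_{B'}\le r_B$. Hence $U_\lambda(B)\subseteq(\lambda+1)B$, which gives the required inclusions.

We claim that, if $r_{B'}<r_B$ and $O_{B'}$ meets $U_\lambda(B)$, then $O_{B'}\subseteq U_\lambda(B)$. This is clear if $O_{B'}$ meets $\lambda B$. Otherwise $O_{B'}$ meets a set $O_{B''}$, with $r_{B''}<r_B$, which meets $\lambda B$. By induction one of these two sets contains the other. As $O_{B'}$ misses $\lambda B$, we must have $O_{B'}\subseteq O_{B''}\subseteq U_\lambda(B)$.

Declare $O_B$ to be the parent of $I_B$. To define the parent of $O_{B'}$, let $B$ be the ball of least radius $r_B>r_{B'}$ such that $O_{B'}\subseteq O_B$. The parent is $I_B$ if $O_{B'}\subseteq I_B$, and $O_B$ otherwise. If there is no such $B$, then $O_{B'}$ is a root. By the claim, and since the sets $O_B$ belonging to distinct balls of equal radius are disjoint, this forest has the required properties.
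\end{proof}

\end{document}
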